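\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=25mm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bfE}{\mathbf{E}}
\newcommand{\bfP}{\mathbf{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\ip}[1]{\langle #1\rangle}

\title[Marginal laws and invariance principles]{The marginal laws that separate quenched and annealed invariance principles for the random conductance model}
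\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which laws on $(0,\infty)$ are the marginal of an ergodic conductance environment on $\Z^d$ satisfying the weak (annealed) invariance principle but not the quenched one. For $d\ge3$ they are the laws with infinite mean. For $d=2$ they are the laws under which the conductance and its reciprocal both have infinite mean.
\end{abstract}

\maketitle

\section{Introduction}

Fix $d\ge2$ and write $E_d$ for the set of nearest neighbour edges of $\Z^d$. An \emph{environment} is a random family $\mu=(\mu_e)_{e\in E_d}$ of conductances in $(0,\infty)$, defined on $(\Omega,\mathcal F,\bP)$. All our environments are stationary and ergodic under translations. An environment has \emph{marginal} $\nu$ if every $\mu_e$ has law $\nu$, and is \emph{symmetric} if lattice isometries preserve its law. It is a \emph{factor of i.i.d.} if it is a translation equivariant measurable function of i.i.d.\ labels on the sites; it is then mixing.

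Let $X$ be the variable speed random walk, with generator
\[
\cL f(x)=\sum_{y\sim x}\mu_{xy}(f(y)-f(x)).
\]
Its law from $x$ is $P^x_\om$, and $\bfP=\bE P^0_\om$ is the annealed law, with expectation $\bfE$. Put $X^{(\eps)}_t=\eps X_{t/\eps^2}$ and $\cD=D([0,1],\R^d)$. We write $W$ for standard Brownian motion and $d_P$ for the Prokhorov distance, on $\cD$ or on $\R^d$.

\begin{definition}
Let $\Sigma$ be a deterministic matrix, and suppose that $X$ does not explode.

(i) The \emph{quenched functional CLT} (QFCLT) holds with limit $\Sigma W$ if the distance $d_P$ between the $P^0_\om$-law of $X^{(\eps)}$ and the law of $\Sigma W$ tends to $0$ as $\eps\to0$, $\bP$-a.s.

(ii) The \emph{weak functional CLT} (WFCLT) holds if this distance tends to $0$ in $\bP$-probability.

(iii) The \emph{averaged functional CLT} (AFCLT) holds if $X^{(\eps)}\Rightarrow\Sigma W$ under $\bfP$.

(iv) The \emph{quenched CLT} (QCLT) holds if, $\bP$-a.s., $X_t/\sqrt t\Rightarrow\Sigma W_1$ under $P^0_\om$.
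\end{definition}

By scaling, nothing changes if $[0,1]$ is replaced by $[0,T]$. The WFCLT holds whenever $\bE\mu_e<\infty$ \cite{KV,DFGW}. The QFCLT holds for i.i.d.\ environments with any marginal \cite{BD,ABDH}. For ergodic environments, suppose that $\bE\mu_e^p$ and $\bE\mu_e^{-q}$ are finite. The QFCLT was proved by Biskup \cite{Bi} for $d=2$ and $p=q=1$, by Andres, Deuschel and Slowik \cite{ADS} for $1/p+1/q<2/d$, and by Bella and Sch\"affner \cite{BS} for $d\ge3$ and $1/p+1/q<2/(d-1)$. See \cite{An} for a survey.

Barlow, Burdzy and Tim\'ar \cite{BBT1} showed that the two principles differ. For $d=2$ and $p<1$ they built a symmetric environment with $\bE(\mu_e^p\vee\mu_e^{-p})<\infty$ in which the WFCLT holds along a sequence $\eps_n$ and the QFCLT fails. They also outlined a version for $d\ge3$. In \cite{BBT2} they obtained the WFCLT as $\eps\to0$, for $d=2$. These examples have a marginal dictated by the construction, with both $\bE\mu_e$ and $\bE\mu_e^{-1}$ infinite.

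Our main result identifies all the marginals for which such an example exists. For a law $\nu$ on $(0,\infty)$ put
\[
m_+=\int s\,\nu(ds),\qquad m_-=\int s^{-1}\,\nu(ds).
\]

\begin{theorem}\label{T:main}
Let $d\ge2$ and let $\nu$ be a probability measure on $(0,\infty)$.

(a) There is an environment with marginal $\nu$ for which the WFCLT holds and the QFCLT fails if and only if
\[
m_+=m_-=\infty\quad\text{when }d=2,\qquad\qquad m_+=\infty\quad\text{when }d\ge3.
\]

(b) There is an environment with marginal $\nu$ for which the WFCLT holds and the QCLT fails if and only if $m_+=m_-=\infty$.
\end{theorem}

This follows at once from the next two theorems. The first, which takes up most of the paper, supplies the examples.

\begin{theorem}\label{T:ex}
(a) Let $d\ge2$, $m_+=m_-=\infty$ and $\sigma>0$. There is a symmetric factor of i.i.d.\ with marginal $\nu$ for which the WFCLT holds with limit $\sigma W$ while, $\bP$-a.s., \emph{every} probability measure on $\R^d$ is a weak limit point, as $t\to\infty$, of the $P^0_\om$-laws of $X_t/\sqrt t$.

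(b) Let $d\ge3$, $m_+=\infty$ and $m_-<\infty$. There is a symmetric factor of i.i.d.\ with marginal $\nu$ for which the WFCLT holds with limit $\sigma W$, for some $\sigma>0$, while $\bP$-a.s.\ the $P^0_\om$-laws of $X^{(\eps)}$, $\eps\le1$, are not tight.
\end{theorem}

\begin{theorem}\label{T:pos}
(a) If $\bE\mu_e<\infty$ for all $e$, then the QFCLT holds.

(b) Suppose that $\bE\mu_e^{-1}<\infty$ for all $e$ and that the AFCLT holds with limit $\Sigma W$. Then $\bP$-a.s.\ the finite dimensional distributions of $X^{(\eps)}$ under $P^0_\om$ converge to those of $\Sigma W$. If $d=2$, the QFCLT holds.
\end{theorem}

\begin{remark}
(1) Let $\varphi\ge0$ satisfy $\varphi(s)=o(s)$ as $s\to\infty$. In every dimension $d\ge2$ we obtain examples with $\bE\varphi(\mu_e\vee\mu_e^{-1})<\infty$, satisfying the WFCLT as $\eps\to0$. For $d\ge3$ we can also have $\mu_e\ge1$, which is impossible for $d=2$.

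(2) Theorem \ref{T:pos}(a) is the statement asked about in \cite[Section 1]{BBT1}. We need it only for the necessity in Theorem \ref{T:main}, and include a proof.

(3) Theorem \ref{T:main} remains true with the AFCLT in place of the WFCLT. We do not treat marginals with an atom at $0$.
\end{remark}

We take the general scheme of the construction from \cite{BBT1}. Obstacles are added at widely separated scales and occupy volume fractions $\theta_n\to0$ with $\sum\theta_n=\infty$, and high and low conductances are balanced to control the diffusivity. Our obstacles, however, are macroscopic regions filled with sparse random wires or walls. This lets us use the tails of $\nu$ exactly, however heavy or irregular they are. The obstacle for Theorem \ref{T:ex}(b) carries the walk along thin fibres which are almost invisible to the effective conductivity. It is related to the nonlocal effects of highly conducting fibres in homogenization \cite{BeBo}, which are known to be absent in the plane \cite{BCD}.

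Section \ref{s:pos} proves Theorem \ref{T:pos}, and Sections \ref{s:con}--\ref{s:fail} prove Theorem \ref{T:ex}. Constants $c,C,c_i$ depend only on $d$ unless other arguments are shown. We write $B(x,r)$ for the $\ell^\infty$ ball in $\Z^d$ and $|U|$ for the volume of $U\subset\R^d$.

\section{Averaged and quenched invariance principles}\label{s:pos}

Let $(T_z)$ be the ergodic action of $\Z^d$ on $\Omega$. A random function $g$ of a site, or of an ordered pair of neighbours, is \emph{stationary} if $g(T_z\om,\cdot)=g(\om,\cdot+z)$. For functions of a site we write $\bE g=\bE g(0)$. A \emph{field} is a stationary antisymmetric function $h$ of pairs of neighbours. Put
\[
\|h\|^2=\|h\|_\mu^2=\bE\sum_{y\sim0}\mu_{0y}|h(0,y)|^2,\qquad \dv h(x)=\sum_{y\sim x}\mu_{xy}h(x,y).
\]
Write $\nabla f(x,y)=f(y)-f(x)$ and $\Gamma(f)(x)=\sum_{y\sim x}\mu_{xy}|\nabla f(x,y)|^2$. If $\nabla f$ is a field, we say that $f$ has stationary increments and put $\|f\|=\|\nabla f\|$. For stationary $\phi$ we have $\ip{\nabla\phi,h}=-2\bE[\phi\dv h]$, provided $\bE|\phi(0)|\sum_y\mu_{0y}|h(0,y)|<\infty$.

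We use the following standard facts \cite{DFGW,Bi}. If $X$ does not explode, then $T_{X_t}\om$ is stationary, reversible and ergodic under $\bfP$. If moreover $\Phi$ has stationary increments, $\Phi(0)=0$, $\|\Phi\|<\infty$ and $\cL\Phi=0$, then the martingale $\Phi(X)$ satisfies the QFCLT. If $\bE\mu_e<\infty$, there is no explosion and there are \emph{harmonic coordinates} $\Phi(x)=x+\chi(x)$ with these properties, where $\chi$ is a limit in $\|\cdot\|$ of bounded stationary functions.

The first lemma is the Lyons--Zheng decomposition \cite{LZ}.

\begin{lemma}\label{L:fb}
If $\bE\mu_e<\infty$, then $\bfE\sup_{s\le t}|\int_0^s\dv h(X_r)\,dr|^2\le7t\|h\|^2$ for every field $h$.
\end{lemma}

\begin{proof}
Let $A_s$ be the integral and $H_s=\sum_{r\le s}h(X_{r-},X_r)$. Then $M=H-A$ is a martingale with $\bfE|M_t|^2=t\|h\|^2$. The same martingale $\hat M$ for the walk reversed at time $t$ satisfies $\hat M_t-\hat M_{t-s}=-H_s-A_s$ at continuity times. So $2A_s=-M_s-\hat M_t+\hat M_{t-s}$, and Doob's inequality applies.
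\end{proof}

\begin{lemma}\label{L:small}
Let $\bE\mu_e<\infty$. Let $f$ be real, with stationary increments, $f(0)=0$ and $0<\|f\|<\infty$. For each $b>0$, $\bP$-a.s.,
\[
\limsup_{t\to\infty}P^0_\om\Big(\sup_{s\le t}|f(X_s)|>b\sqrt t\Big)\le32\|f\|^2/b^2 .
\]
\end{lemma}

\begin{proof}
Put $f_0=f$ and $r_j=2^j$. Given $f_j$, let $w_j=1+\Gamma(f_j)$, and let $u_j$ minimise the convex, coercive functional
\[
\|f_j+u\|^2+2r_j^{-2}\bE[u^2w_j]
\]
over stationary $u$ with $|u|\le r_j$. Put $f_{j+1}=f_j+u_j$ and $q_j=u_j\cL f_{j+1}$. The first order conditions say that $\cL f_{j+1}-r_j^{-2}u_jw_j$ vanishes where $|u_j|<r_j$, and has the sign of $u_j$ or vanishes elsewhere. Hence, for $0<\delta<1$,
\begin{equation}\label{e:q}
q_j\ge r_j^{-2}u_j^2w_j,\qquad r_j|\cL f_{j+1}|\le\delta w_j+q_j/\delta .
\end{equation}
(For the second bound, distinguish $|u_j|\le\delta r_j$ from $|u_j|>\delta r_j$.) Let $h_j(x,y)=(u_j(x)+u_j(y))\nabla f_{j+1}(x,y)$. Expanding the square in $\Gamma(f_{j+1}-u_j)$ gives
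\begin{equation}\label{e:Gam}
\Gamma(f_j)=\Gamma(f_{j+1})+\Gamma(u_j)+4q_j-2\dv h_j .
\end{equation}
Taking expectations, $\sum_j(\|u_j\|^2+4\bE q_j)\le\|f\|^2$. By \eqref{e:q},
\[
\|h_j\|^2\le4\bE[u_j^2\Gamma(f_{j+1})]\le8r_j^2(\bE q_j+\|u_j\|^2).
\]
So $H_k=\sum_{j<k}h_j$ satisfies $\sum_k4^{-k}\|H_k\|^2<\infty$, by Young's convolution inequality. Also $\Gamma(f_k)\le\Gamma(f)+2\dv H_k$, by \eqref{e:Gam}.

Fix $N\ge(32/b)^2$ and put $t_k=N4^k$. The time averages of $\dv H_k$, $\dv H_{k+1}$ and $q_k$ along the walk over $[0,t_k]$ tend to $0$, $\bfP$-a.s. For the first two this follows from Lemma \ref{L:fb}, and for the third from $\sum\bE q_k<\infty$. By the ergodic theorem, the time averages of $\Gamma(f_k)$ and $\Gamma(f_{k+1})$ have upper limit at most $\|f\|^2$. Then \eqref{e:q}, with $\delta$ arbitrarily small, gives $\int_0^{t_k}|\cL f_{k+1}(X_s)|\,ds=o(\sqrt{t_k})$.

Since $|f-f_{k+1}|\le2^{k+1}$, for $s\le t_k$ we obtain
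\[
|f(X_s)-M^k_s|\le4\cdot2^k+o(\sqrt{t_k})\le(b/8+o(1))\sqrt{t_k},
\]
where $M^k$ is a martingale with bracket $\int_0^s\Gamma(f_{k+1})(X_r)\,dr$. For $t_k/4\le t\le t_k$, apply Lenglart's inequality $P(\sup|M|>\lambda)\le A\lambda^{-2}+P(\ip M>A)$ with $\lambda=b\sqrt{t_k}/4$ and $A=2\|f\|^2t_k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:pos}(a)]
Each coordinate of $\chi$ is the sum of a bounded function and a function $f$ with $\|f\|$ arbitrarily small. By Lemma \ref{L:small}, $\bP$-a.s., $\sup_{s\le t}|\chi(X_s)|/\sqrt t\to0$ in $P^0_\om$-probability. As $X=\Phi(X)-\chi(X)$, the QFCLT follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:pos}(b)]
\emph{Step 1: harmonic coordinates.} Let $\mathcal H$ be the Hilbert space of real fields $h$ with $\|h\|<\infty$ which sum to zero around cycles. As $\bE\mu_e^{-1}<\infty$, the space $L^2(\mu_e\,d\bP)$ embeds continuously in $L^1(\bP)$. So $m(h)=(\bE h(0,e_j))_{j\le d}$ is continuous on $\mathcal H$. We show that $m$ is onto $\R^d$.

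Fix $\xi\in\R^d$. Let $g(x)=e^{i\eps\xi\cdot x}$, $t=\eps^{-2}$ and $u=P_tg$, where $P_t$ is the semigroup of $X$. Then $u=gv$ with $v$ stationary, and the AFCLT gives $\bE v\to v_0=e^{-|\Sigma^T\xi|^2/2}>0$. By the spectral theorem in $\ell^2(\Z^d)$,
\[
\sum_x\Gamma(P_t(g1_{B(0,2N)}))(x)\le(4N+1)^d/t .
\]
Take expectations and translate. For some $x_N\in B(0,N)$ we get $\bE\Gamma(P_t(g1_{B(-x_N,2N)}))(0)\le C/t$. By Fatou's lemma, $\bE\Gamma(u)(0)\le C\eps^2$.

The function $h_\eps(x,y)=\eps^{-1}\nabla u(x,y)/g(x)$ is stationary. Along a sequence $\eps\to0$ it converges weakly in $L^2(\mu_{xy}d\bP)$, and so in $L^1$, to some $h(x,y)$. Since $g\to1$ pointwise, $h$ is also the weak limit of the gradients $\eps^{-1}\nabla u$. Thus $\operatorname{Im}h\in\mathcal H$. Finally $\bE h(0,e_j)=\lim\eps^{-1}(e^{i\eps\xi_j}-1)\bE v=iv_0\xi_j$, so $m$ is onto.

Let $\nabla\Phi^j$ be the element of least norm in $m^{-1}(e_j)$, with $\Phi(0)=0$. It is orthogonal to $\nabla\phi$ whenever $\phi$ is bounded, stationary and supported where $\sum_y\mu_{xy}\le K$, for some $K$. Hence $\cL\Phi=0$, and $\Phi(X)$ satisfies the QFCLT. The function $\chi(x)=\Phi(x)-x$ has stationary integrable increments of mean zero. It remains to show that $\chi(X)$ is negligible; the AFCLT then identifies the limit.

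\emph{Step 2: fixed times.} As in \cite{BB}, $\chi$ is sublinear on average. Indeed, by the ergodic theorem the gradients of $n^{-1}\chi(\lfloor n\,\cdot\rfloor)$ are a.s.\ locally bounded as measures and tend to zero as distributions. By compactness in $BV$, the average of $|\chi-\bar\chi_n|$ over $B(0,n)$ is $o(n)$, where $\bar\chi_n$ is the average of $\chi$ there. So $\bar\chi_n-\bar\chi_{\lfloor n/2\rfloor}=o(n)$, whence $\bar\chi_n=o(n)$, and the average of $|\chi|$ is $o(n)$.

Fix $\delta<1/4$. Call $x$ \emph{$N$-good} if, for all $n\ge N$, at most $n^d/2$ sites $y\in B(x,n)$ have $|\chi(y)-\chi(x)|>\delta n$. A.s.\ the origin is $N'$-good for some $N'$. Suppose that $x$ is $N$-good and $n=|x|_\infty\ge N\vee N'$. As $B(0,n)\cap B(x,n)$ has more than $n^d$ sites, $|\chi(x)|\le2\delta|x|$, and hence $|\chi(x)|\le4\delta|\Phi(x)|$.

Let $p(t)=P^0_\om(X_t\text{ is $N$-good})$. We use Stein's square function argument \cite{St}. The spectral theorem for $T_{X_t}\om$ gives $\bE\int_0^\infty tp'(t)^2dt<\infty$. So a.s.
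\[
p(t)-\frac1t\int_0^tp(s)\,ds=\frac1t\int_0^tsp'(s)\,ds\to0,
\]
and $p(t)\to\bP(0\text{ is $N$-good})$ by the ergodic theorem. Letting $N\to\infty$ and then $\delta\to0$, we find that a.s.\ $\chi(X_t)/\sqrt t\to0$ in $P^0_\om$-probability. This gives the finite dimensional distributions.

\emph{Step 3: $d=2$.} We follow \cite{BB,Bi}. By Birkhoff's theorem $\chi(ne_j)/n$ converges as $n\to\pm\infty$. The limit has mean zero and is invariant under all translations, so it vanishes. Call $x$ \emph{$K$-regular} if $|\chi(x+ne_j)-\chi(x)|\le K+\delta|n|$ for all $n\in\Z$ and $j=1,2$. A.s.\ the origin is $K$-regular for some integer $K$. By Birkhoff's theorem again, $K$-regular sites then have positive density on each half axis.

The lines through these sites cut the plane into rectangles. Those meeting $B(0,n)$ have diameter $o(n)$, and $|\chi|\le2K+4\delta n$ on their boundaries for large $n$. The maximum principle for $\Phi^j$ gives $|\chi^j|\le2K+4\delta n+o(n)$ inside them. Thus $\chi(x)=o(|x|)$, and the QFCLT follows.
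\end{proof}

\section{Construction of the environment}\label{s:con}

From now on $m_+=\infty$. Put $J_K=[1/K,K]$ and $\nu_K=\nu(\,\cdot\mid J_K)$. Let $\mu$ be a symmetric environment with values in some $J_K$, and let $\Phi$ be its harmonic coordinates. Its \emph{effective conductivity} $a=a(\mu)$ is given by
\begin{equation}\label{e:var}
2da=\|\Phi\|^2=\inf\{\|x+\phi\|^2:\ \phi\text{ bounded, stationary, $\R^d$-valued}\}.
\end{equation}
The QFCLT holds with limit $\sqrt{2a}\,W$. By symmetry and orthogonality,
\begin{equation}\label{e:flux}
\bE\mu_{0e_j}\nabla\Phi^i(0,e_j)=a\delta_{ij},\qquad
\sum_j\bE\mu_{0e_j}\nabla\Phi^i(0,e_j)\nabla\Phi^k(0,e_j)=a\delta_{ik}.
\end{equation}
For $b>0$, let $\Delta(\mu,b,\eps)$ be the expected Prokhorov distance between the $P^0_\om$-law of $X^{(\eps)}$ and the law of $\sqrt{2b}\,W$. We use this notation for any environment without explosion.

Let $Q_r=[-r,r)^d$. A \emph{polycube} is a finite union of half-open dyadic cubes. We call it connected if its interior is connected; it then satisfies the Poincar\'e inequality. A \emph{pattern} is a pair $S=(S^+,S^-)$ of disjoint nonempty polycubes in $Q_1$, and we put $S^0=\R^d\setminus(S^+\cup S^-)$. The letter $R$ denotes a power of $2$ so large that the cubes of $RS^\pm$ have integer corners. The edge $\{x,x+e_i\}$ is said to lie in $U$ if $x\in U$.

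\subsection*{One step}
Fix a small constant $\theta_*=\theta_*(d)\le21^{-d}/3$. We are given a symmetric factor of i.i.d.\ $\mu$ with marginal $\nu_K$, a pattern $S$, and $0<\theta\le\theta_*$ such that
\begin{equation}\label{e:room}
\nu(J_K^c)\le\tfrac14\theta\min(|S^+|,|S^-|).
\end{equation}
For $K'>K$ put
\[
I^+=(K,K'],\qquad I^-=[1/K',1/K),\qquad p^\pm=\frac{\nu(I^\pm)}{\nu(J_{K'})\,\theta|S^\pm|}\le\frac12 .
\]

Select each lattice line parallel to an axis with probability $p^+$, and give it a value with law $\nu(\,\cdot\mid I^+)$. The selected lines are the \emph{wires}. For $i\le d$ and $k\in\Z$, select the layer of edges $\{x,x+e_i\}$ with $x_i=k$ with probability $p^-$, and give it a value with law $\nu(\,\cdot\mid I^-)$. The selected layers are the \emph{walls}. All these choices are independent of each other and of $\mu$.

Let $\mu^+$ be $\mu$ overwritten by the wires, let $\mu^-$ be $\mu$ overwritten by the walls, and let $\mu^\#=\mu$ when $\#=0$. These environments are symmetric. They are jointly ergodic, being mixing in the direction $(1,\dots,1)$. Put $a^\pm=a(\mu^\pm)$ and $a^0=a$.

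\begin{lemma}\label{L:apm}
We have $a^-\le a\le a^+$. As $K'\to\infty$, $a^+\to\infty$; if $m_-=\infty$, also $a^-\to0$.
\end{lemma}

\begin{proof}
The first claim follows from \eqref{e:var}, since $\mu^-\le\mu\le\mu^+$. Let $\zeta_e$ be the value of the wire through $e$, or $0$ if there is none. As $\zeta$ is constant along lines, $\bE\zeta_{0e_i}\nabla\phi(0,e_i)=0$ for bounded stationary $\phi$. So \eqref{e:var} gives $a^+\ge\bE\zeta_e\ge\int_{I^+}s\,\nu(ds)$.

Next let $\zeta_e$ be the value of the wall through $e$, or $K$ if there is none. Then $\mu^-\le\zeta$. In the layered environment $\zeta$, the $i$th harmonic coordinate depends only on $x_i$, and $a(\zeta)=1/\bE\zeta_e^{-1}$. So $1/a^-\ge\int_{I^-}s^{-1}\nu(ds)$.
\end{proof}

The \emph{patchwork} $\kappa^R$ equals $\mu^\#$ on the edges in $RS^\#$, for $\#\in\{+,-,0\}$. We scatter copies of it through $\Z^d$. Mark sites independently with probability $p$, and let $\Pi$ consist of the marked $z$ with no other mark in $B(z,10R)$. Since $\theta\le21^{-d}/3$, we can choose $p$ so that $\bP(0\in\Pi)=\theta R^{-d}$.

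Attach to each site $z$ an independent copy of the wires and walls, and an independent uniform lattice isometry $\gamma_z$ fixing $0$. For $z\in\Pi$, take the wire edges in $RS^+$ and the wall edges in $RS^-$ from this copy, map them by $x\mapsto z+\gamma_zx$, and overwrite $\mu$ with their values. Call the result $\mu'$, and put $a'=a(\mu')$. In the coordinates attached to a given $z\in\Pi$, the pair $(\mu,\mu')$ has the law of $(\mu,\kappa^R)$ on the edges in $RQ_2$.

\begin{lemma}\label{L:marg}
$\mu'$ is a symmetric factor of i.i.d.\ with marginal $\nu_{K'}$. A given edge is overwritten with probability at most $2\nu(J_K^c)$.
\end{lemma}

\begin{proof}
The rule is equivariant and has a symmetric law. There are $dR^d|S^\pm|$ edges in $RS^\pm$. So a given edge receives a value in $A\subset I^\pm$ with probability $\theta|S^\pm|p^\pm\nu(A\mid I^\pm)=\nu(A)/\nu(J_{K'})$, independently of $\mu$. The remaining probability, $\nu(J_K)/\nu(J_{K'})$, is distributed according to $\nu_K$.
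\end{proof}

\subsection*{Iteration}
In Section \ref{s:choice} we fix in advance a sequence $\theta_n\to0$ in $(0,\theta_*]$ and finite sets $\cS_n$ of patterns. We start from an i.i.d.\ environment $\mu^0$ with marginal $\nu_{K_0}$, and $\eps_0=L_0=1$. We obtain $\mu^n$ from $\mu^{n-1}$ by one step with fresh randomness and parameters $\theta_n$, $S_n\in\cS_n$, $K'=K_n$ and $R=R_n$. Put $a_n=a(\mu^n)$. At step $n$ we choose $S_n,K_n,R_n,\eps_n,L_n$, in this order, subject to the following conditions.
\begin{enumerate}[(i)]
\item $K=K_n$ satisfies \eqref{e:room} for $\theta_{n+1}$ and all $S\in\cS_{n+1}$. This is also required for $n=0$.
\item $K_n>K_{n-1}$ and $\nu(J_{K_n}^c)\le2^{-n}L_{n-1}^{-d}$. Also $a^+$, and in case (a) of Theorem \ref{T:ex} $1/a^-$, are as large as Corollary \ref{C:cond}(b), Lemma \ref{L:cage} or Lemma \ref{L:fibre} requires for $S_n$.
\item $R_n\ge L_{n-1}$, and $R_n$ is large enough for \eqref{e:step}, Proposition \ref{P:stab} and \eqref{e:An}.
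\item $\eps_n\le\frac12\min(\eps_{n-1},1/R_n)$, and $\Delta(\mu^n,a_n,\eps)\le1/n$ for all $\eps\le\eps_n$.
\item $L_n\ge L_{n-1}$, and a Poisson variable of mean $2dK_n\eps_n^{-2}$ exceeds $L_n-n-1$ with probability at most $1/n$.
\end{enumerate}
Each condition asks only that the parameter being chosen be large enough (small enough, for $\eps_n$) in terms of those already fixed. For (ii) this uses Lemma \ref{L:apm}.

\begin{theorem}\label{T:lim}
The limit $\mu=\lim\mu^n$ exists a.s.\ and is a symmetric factor of i.i.d.\ with marginal $\nu$. There are events $B_n$, independent of $\mu^0$ and of steps $1,\dots,n$, with $\bP(B_n)\to1$ and the following property. On $B_n$, the walks in $\mu$ and $\mu^n$ started at any $y\in B(0,n)$ can be coupled to agree up to time $\eps_n^{-2}$ with probability at least $1-1/n$. In particular, the walk in $\mu$ does not explode.
\end{theorem}

\begin{proof}
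By Lemma \ref{L:marg}, (ii) and the Borel--Cantelli lemma, each edge is overwritten finitely often. This gives the first assertion.

Let $B_n$ be the event that no edge in $B(0,L_n)$ is overwritten after step $n$. Since $R_{n+1}\ge L_n$, step $n+1$ affects this ball with probability at most $C\theta_{n+1}$. By (ii), later steps affect it with probability at most $CL_n^d\sum_{k>n}\nu(J_{K_k}^c)\le C2^{-n}$. The walk in $\mu^n$ jumps at rate at most $2dK_n$, so (v) gives the coupling.
\end{proof}

\section{Choice of the patterns}\label{s:choice}

We first compare $a'$ with $a$ in a single step, letting $R\to\infty$ with all other parameters fixed. Identify a function $u$ on $\Z^d$ with $u(\lfloor R\,\cdot\rfloor)$ on $\R^d$. Let $\alpha=a^\#$ on $S^\#$, and put
\[
D_R(u)=R^{2-d}\sum_e\kappa^R_e|\nabla u(e)|^2,\qquad
N^i_R(u)=R^{1-d}\sum_e\mu_e\nabla u(e)\nabla\Phi^i(e),\qquad
D(u)=\int_{Q_2}\alpha|\nabla u|^2,
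\]
where the sums run over the edges in $RQ_2$. The next lemma is a standard form of homogenization, proved with oscillating test functions \cite{MT,Ko}.

\begin{lemma}\label{L:hom}
(a) Almost surely the following holds. Every sequence $u_R$ with $D_R(u_R)$ and $\|u_R\|_{L^2(Q_2)}$ bounded has a subsequence converging in $L^2(Q_2)$ to some $u\in H^1(Q_2)$. Along it,
\[
\liminf D_R(u_R)\ge D(u),\qquad N^i_R(u_R)\to a\int_{Q_2}\partial_iu .
\]
(b) For $\eta>0$ there are bounded stationary $\phi^\#$ with $\|x+\phi^\#\|^2_{\mu^\#}\le(1+\eta)2da^\#$ and the following property. Put $\Psi(x)=x+\phi^\#(x)$ for $x\in RS^\#$. For smooth $f$, $D_R(f(\Psi/R))$ converges a.s.\ and in $L^1$ to a constant at most $(1+\eta)D(f)$.
\end{lemma}

\begin{proof}
(a) Compactness follows from ellipticity and Rellich's theorem. Let $V$ be the interior of $S^\#\cap Q_2$, let $\psi\in C_c^\infty(V)$, and let $\Phi_\#$ be the harmonic coordinates of $\mu^\#$. Sum by parts, using harmonicity, and apply the ergodic theorem and \eqref{e:flux}. With $\psi$ evaluated at $x/R$ on the edge $\{x,x+e_j\}$, this gives
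\begin{equation}\label{e:dc}
R^{1-d}\sum_e\mu^\#_e\,\psi\,\nabla u_R\,\nabla\Phi^i_\#\ \longrightarrow\ -a^\#\int u\,\partial_i\psi=a^\#\int\psi\,\partial_iu .
\end{equation}
Now take $\psi_1,\dots,\psi_d\in C_c^\infty(V)$, and use $|\nabla u_R|^2\ge2g\nabla u_R-g^2$ with $g=R^{-1}\sum_i\psi_i\nabla\Phi^i_\#$. The contribution of $V$ to $D_R(u_R)$ has lower limit at least $a^\#\int\sum_i(2\psi_i\partial_iu-\psi_i^2)$. Optimise over the $\psi_i$ and sum over $\#$.

The limit \eqref{e:dc} also holds for $\mu$, with $V$ the interior of $Q_2$. Letting $\psi\to1$ in $L^2(Q_2)$, and bounding the error by Cauchy--Schwarz and the ergodic theorem, gives the limit of $N^i_R$.

(b) Take $\phi^\#$ to be a function of $\mu^\#$ with $x+\phi^\#$ close to $\Phi_\#$ in norm. On edges within one phase, use Taylor's formula, the ergodic theorem and \eqref{e:flux}. The $O(R^{d-1})$ edges between phases contribute $O(1/R)$. All the quantities are uniformly bounded.
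\end{proof}

\begin{proposition}\label{P:cond}
For every smooth $\R^d$-valued $\psi$ with compact support in the interior of $Q_2$,
\begin{equation}\label{e:up}
\limsup_{R\to\infty}d(a'-a)\le\theta\int_{Q_2}\big(\alpha|I+\nabla\psi|^2-da\big).
\end{equation}
Moreover,
\begin{equation}\label{e:low}
\liminf_{R\to\infty}d(a'-a)\ge\theta\inf_{v\in H^1(Q_2;\R^d)}\int_{Q_2}\big(\alpha|\nabla v|^2-2a\,\nabla\!\cdot v+da\big).
\end{equation}
\end{proposition}

\begin{proof}
Take $\phi^\#$ as in Lemma \ref{L:hom}(b). By averaging, we may assume that $\phi^0$ commutes with lattice isometries. Let $f(y)=y+\psi(y)$. Define $F=Rf(\Psi/R)$ on $RQ_2$, in the coordinates attached to each $z\in\Pi$, and $F=x+\phi^0$ elsewhere. For large $R$ the two definitions agree near the boundaries of the cubes, and $F-x$ is bounded and stationary. As $\Pi$ has density $\theta R^{-d}$, \eqref{e:var} gives
\[
da'\le\tfrac12\|F\|^2_{\mu'}\le(1+\eta)da+\theta\big(\bE D_R(f(\Psi/R))-da|Q_2|\big).
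\]
Let $R\to\infty$ and then $\eta\to0$ to obtain \eqref{e:up}.

Let $\Phi'$ be the harmonic coordinates of $\mu'$. Since $\Phi'-\Phi$ is a limit of bounded stationary functions, $\ip{\nabla\Phi',\nabla\Phi}_\mu=\|\Phi\|_\mu^2$. So
\[
2d(a'-a)=\|\Phi'\|^2_{\mu'}-2\ip{\nabla\Phi',\nabla\Phi}_\mu+\|\Phi\|_\mu^2 .
\]
Edges with $\mu'_e=\mu_e$ make a nonnegative contribution to the right side. Discarding those outside the cubes, we get $d(a'-a)\ge\theta\,\bE Y_R$, where
\[
Y_R=\min_v\Big\{D_R(v)-2\sum_iN^i_R(v^i)\Big\}+G_R,\qquad G_R=R^{-d}\sum_{e\text{ in }RQ_2}\mu_e|\nabla\Phi(e)|^2 .
\]
Here $G_R\to da|Q_2|$ a.s.\ and in $L^1$. By ellipticity, $Y_R\ge-C(K')G_R$, and the minimisers satisfy $D_R(v)\le C(K')G_R$. Normalise them to have mean zero. The Poincar\'e inequality, Lemma \ref{L:hom}(a) and Fatou's lemma give \eqref{e:low}.
\end{proof}

Let $b^+(S)$ be the infimum of $\int|\nabla\psi|^2$ over those $\psi$ as above for which $y+\psi(y)$ is locally constant near the closure of $S^+$. Let $b^-(S)$ be the least volume of a cube $Z$ with $S^-\subset Z\subset Q_1$. Both are at most $C$. Define
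\[
S_\uparrow=(Q_1\setminus Q_{1/2},\,Q_{1/2}),\qquad S_\downarrow=(Q_{1/2},\,Q_1\setminus Q_{1/2}).
\]

\begin{corollary}\label{C:cond}
(a) All limit points of $a'/a-1$ as $R\to\infty$ lie in $[-C\theta b^-(S),\,\theta b^+(S)]$.

(b) If $S=S_\uparrow$ and $a^+/a$ is large enough, they are at least $2\theta$. If $S=S_\downarrow$ and $a/a^-$ is large enough, they are at most $-2\theta$.
\end{corollary}

\begin{proof}
(a) For $\psi$ as in the definition of $b^+$ we have $\alpha|I+\nabla\psi|^2\le a|I+\nabla\psi|^2$ everywhere. So the integral in \eqref{e:up} is at most $a\int|\nabla\psi|^2$.

For the lower bound, let $2Z\subset Q_2$ be the concentric double of $Z$. The divergence theorem, with the trace and Poincar\'e inequalities on the connected set $2Z\setminus Z$, gives
\[
\Big|\int_Z\nabla\!\cdot w\Big|\le C|Z|^{1/2}\|\nabla w\|_{L^2(2Z\setminus Z)} .
\]
Put $w=v-y$. The integrand in \eqref{e:low} is at least $a|\nabla w|^2$ off $Z$, and at least $-2a\nabla\!\cdot w-da$ on $Z$. So the integral is at least $-Ca|Z|$.

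(b) For $S_\uparrow$, the integrand in \eqref{e:low} is nonnegative off $Q_1$. Also $|\int_{Q_1}\nabla\!\cdot v|\le C\|\nabla v\|_{L^2(S^+)}$, by the same inequalities. So the integral is at least $2^dda-Ca^2/a^+$. For $S_\downarrow$, take $\psi$ supported inside $Q_1$ with $\psi(y)=-y$ on $Q_{1/2}$. The integral in \eqref{e:up} is then at most $Ca^--2^dda$.
\end{proof}

Since $\theta_*$ is small, we can therefore choose $R_n$ so large that
\begin{equation}\label{e:step}
\begin{gathered}
|\log(a_n/a_{n-1})|\le c_1\theta_n\big(b^+(S_n)+b^-(S_n)\big)\le c_2\theta_n,\\
\log(a_n/a_{n-1})\ge\theta_n\ \text{ if }S_n=S_\uparrow,\qquad
\log(a_n/a_{n-1})\le-\theta_n\ \text{ if }S_n=S_\downarrow .
\end{gathered}
\end{equation}
We now specify $\theta_n$ and $S_n$. We use the patterns $S(\pi,\delta)$ and $S(\delta)$ of Lemmas \ref{L:cage} and \ref{L:fibre}, which depend only on their arguments and on $d$.

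\smallskip\noindent
\emph{Schedule for Theorem \ref{T:ex}(a).} Let $(\pi_j,\delta_j)_{j\ge0}$ list the pairs in which $\pi$ belongs to a countable dense set of laws on $\R^d$ and $1/\delta$ is a positive integer. Group the steps into blocks of a fixed length at least $2c_2+1$. Throughout block $k\ge1$ take $\theta_n=\theta_*/k$. The first step of the block uses $S(\pi_j,\delta_j)$, where $2^j$ is the largest power of $2$ dividing $k$. Every other step uses $S_\uparrow$ if $2a_{n-1}\le\sigma^2$, and $S_\downarrow$ otherwise.

Let $x_n=|\log(2a_n/\sigma^2)|$, and write $\theta=\theta_*/k$. By \eqref{e:step}, the first step of block $k$ increases $x$ by at most $c_2\theta$. Each other step replaces $x$ by at most $\max(x-\theta,c_2\theta)$. So the whole block replaces $x$ by at most $\max(x-c_2\theta,c_2\theta)$. Since $\sum1/k=\infty$, we get $2a_n\to\sigma^2$. Also $x_n\le x_0+2c_2\theta_*$ for all $n$.

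\smallskip\noindent
\emph{Schedule for Theorem \ref{T:ex}(b).} Take $\theta_n=\theta_*/n$ and $S_n=S(1/(5n))$. Then $b^\pm(S_n)\le1/n$, so $|\log(a_n/a_{n-1})|\le C/n^2$. Thus $2a_n$ converges to some $\sigma^2\in(0,\infty)$.

\smallskip
In both cases, as soon as $a_0$ is known we have a constant $A$ such that $1/A\le a_n\le A$ for all $n$.

\section{Weak invariance principle}\label{s:weak}

One step has a small effect on the walk at all scales at once, whatever the pattern.

\begin{proposition}\label{P:stab}
For each $A$ there is a function $\beta_A$, with $\beta_A(\theta)\to0$ as $\theta\to0$, such that the following holds. In any step with $1/A\le a\le A$, for all sufficiently large $R$,
\[
\Delta(\mu',a,\eps)\le\Delta(\mu,a,\eps)+\beta_A(\theta)\qquad\text{for all }0<\eps\le1 .
\]
\end{proposition}

\begin{proof}
Let $X'$ be the walk in $\mu'$, and put $Z=\Pi+RQ_2$ and $\lambda=\theta^{1/(4d)}$.

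\emph{Case 1: $\eps\ge\lambda/R$.} The set $Z$ meets $B(0,R/\lambda^2)$ with probability at most $C\theta\lambda^{-2d}=C\theta^{1/2}$. By the invariance principle for $\mu$, for large $R$, $X$ leaves this ball before time $R^2/\lambda^2$ with annealed probability at most $CA\lambda^2$. Outside these events we can couple $X$ and $X'$ to agree up to time $\eps^{-2}$.

\emph{Case 2: $\eps<\lambda/R$.} Choose a bounded stationary function $\phi$ of $\mu$ such that $\Psi=x+\phi$ satisfies $\|\Psi-\Phi\|^2_\mu\le\theta a$. The stationary matrix
\[
G(x)=\sum_{y\sim x}\mu_{xy}\nabla\Psi(x,y)\nabla\Psi(x,y)^T
\]
is bounded, and $|\bE G-2aI|\le C\theta a$ by orthogonality. By the ergodic theorem we can fix $t_0$, independent of $R$, with
\begin{equation}\label{e:t0}
\bfE\Big|\frac1{t_0}\int_0^{t_0}(G(X_s)-\bE G)\,ds\Big|\le\theta a .
\end{equation}

Fix a smooth $\psi$, supported inside $Q_2$, with $\psi(y)=-y$ near the closure of $Q_1$. Put
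\[
F(x)=\Psi(x)+\sum_{z\in\Pi}R\,\psi\big((\Psi(x)-z)/R\big).
\]
For large $R$ we have $|F(x)-x|\le CR$ and $|\nabla F|\le C|\nabla\Psi|$. Moreover $\nabla F=0$ on overwritten edges, and $\nabla F=\nabla\Psi$ on edges with an endpoint outside $Z$. Define $G'$ like $G$, using $\mu'$ and $F$. Then $G'=G$ off $Z$, and $|G'|\le C|G|$. The set $Z$ has density $4^d\theta$ and is independent of $\mu$. So, with $\tilde G=(G-\bE G)1_{Z^c}$,
\begin{equation}\label{e:G}
\bE|G'-2aI-\tilde G|\le C\theta a,\qquad\|F\|^2_{\mu'}\le2da+C\theta a .
\end{equation}
Corollary \ref{C:cond}(a) gives $a'\ge(1-C\theta)a$ for large $R$. Hence $\|F-\Phi'\|_{\mu'}^2=\|F\|^2_{\mu'}-2da'\le C\theta a$.

Write $F(X'_t)-F(0)=M_t+\int_0^t\cL'F(X'_s)\,ds$. Here $M$ is a martingale for each $\om$, with bracket $\int_0^tG'(X'_s)\,ds$. Since $\cL'F$ is the $\mu'$-divergence of $\nabla(F-\Phi')$, Lemma \ref{L:fb} gives
\begin{equation}\label{e:XM}
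\bfE\sup_{t\le1}|X'^{(\eps)}_t-M^{(\eps)}_t|^2\le C\lambda^2+C\theta A .
\end{equation}
The jumps of $M^{(\eps)}$ are at most $C\eps\sup|\nabla\Psi|$, which is at most $\theta$ for large $R$.

It remains to control the bracket. With probability tending to $1$ as $R\to\infty$, the ball $B(0,\sqrt R)$ lies wholly inside or wholly outside $Z$, and $X'$ does not reach its boundary by time $t_0$. In the first case $\int_0^{t_0}\tilde G(X'_s)\,ds=0$. In the second we can take $X'=X$ on $[0,t_0]$. So \eqref{e:t0} gives $\bfE|\int_0^{t_0}\tilde G(X'_s)\,ds|\le2\theta at_0$ for large $R$. By stationarity the same bound holds on every time interval of length $t_0$. Summing over such intervals and using \eqref{e:G},
\begin{equation}\label{e:br}
\bfE\sup_{t\le1}|\ip{M^{(\eps)}}_t-2atI|\le C\theta A+\eps^2t_0\sup|\tilde G|\le C'\theta A
\end{equation}
for large $R$, uniformly in $\eps<\lambda/R$.

The martingale functional CLT \cite[Theorem 7.1.4]{EK}, applied along sequences, has the following consequence. For each $\beta>0$ there is $\delta=\delta(\beta,A,d)>0$ such that any martingale $M$ with $M_0=0$, jumps at most $\delta$ and $E\sup_{t\le1}|\ip M_t-2atI|\le\delta$ has law within $\beta$ of that of $\sqrt{2a}\,W$. Apply this under $P^0_\om$, using Markov's inequality in \eqref{e:XM} and \eqref{e:br}. It bounds $\Delta(\mu',a,\eps)$ by a function of $\theta$ and $A$ which vanishes as $\theta\to0$.
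\end{proof}

\begin{theorem}\label{T:weak}
With either schedule, the limit environment satisfies the WFCLT with limit $\sigma W$.
\end{theorem}

\begin{proof}
Let $n\ge2$ and $\eps_n\le\eps\le\eps_{n-1}$. By Theorem \ref{T:lim}, Proposition \ref{P:stab} and (iv),
\[
\Delta(\mu,a_{n-1},\eps)\le\bP(B_n^c)+\frac1n+\beta_A(\theta_n)+\frac1{n-1}.
\]
The right side tends to $0$, and $2a_{n-1}\to\sigma^2$.
\end{proof}

\section{Failure of the quenched invariance principle}\label{s:fail}

Consider again a single step. An \emph{extension} of $\kappa^R$ is a configuration $\kappa$ with values in $J_{K'}$ which agrees with $\kappa^R$ on the edges in $RQ_2$. Write $P^y_\kappa$ for the law of the walk in $\kappa$. A property of a site $y$ is \emph{$\rho$-common} if the following holds almost surely. For every $m$, all large $R$ and every extension $\kappa$, there are at least $\rho R^d$ sites $x\in RQ_2$ such that all $y\in B(x,m)$ have the property.

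To prove this, it suffices to treat a subsequence of an arbitrary sequence of pairs $(R,\kappa)$ with $R\to\infty$. If $u_R\to u$ in $L^2_{\rm loc}$, then the translates of $u_R$ by the finitely many sites of $B(0,m)$ also converge to $u$. So the neighbourhoods $B(x,m)$ will cause no difficulty.

The first pattern is a highly conducting chamber inside a thin insulating shell.

\begin{lemma}\label{L:cage}
For each law $\pi$ on $\R^d$ and $\delta>0$ there are a pattern $S(\pi,\delta)$, $s\in(0,1]$ and $\rho>0$ such that, if $a^+$ and $1/a^-$ are large enough, the following property is $\rho$-common: the $P^y_\kappa$-law of $(X_{s^2R^2}-y)/(sR)$ is within $\delta$ of $\pi$.
\end{lemma}

\begin{proof}
Choose a connected polycube $U$, with $0$ in its interior, whose uniform law $\pi_U$ is within $\delta/3$ of $\pi$. To find one, approximate $\pi$ by finitely many atoms and replace these by small polycubes of proportional volumes. Then join these to each other and to the origin by tubes of negligible volume.

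Choose a power of two $s\le1$ with $S^+=sU\subset Q_{1/2}$, and a dyadic $r$ with $Q_r\subset S^+$ and $\sqrt d\,r/s<\delta/3$. Write $\bar g$ for the mean of $g$ over $S^+$. There are $\eta_1>0$ and a finite family $\cG\ni1$ of continuous functions bounded by $1$ with this property: if $|Eg(Y)-\bar g|<\eta_1$ for all $g\in\cG$, then the law of $Y/s$ is within $\delta/3$ of $\pi_U$. Put $\eta=\eta_1^2|Q_r|/(1024\,\#\cG)$. Take a polycube $V\subset Q_1$ whose interior contains the closure of $S^+$, with $|V\setminus S^+|\le\eta$. Let $S^-=V\setminus S^+$.

Let $P$ be the transition operator of $\kappa$ at time $s^2R^2$. Norms below are in $L^2(\R^d)$. Take a smooth $0\le f\le1$, supported inside $V$ and equal to $1$ near the closure of $S^+$. If $a^-$ is small, Lemma \ref{L:hom}(b) shows that $f_R=f(\Psi/R)$ has $D_R(f_R)\le\eta$ for large $R$. By the spectral theorem, $\|Pf_R-f_R\|^2\le\eta$. Also $\|f_R-1_{S^+}\|^2\le\eta$, so
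\begin{equation}\label{e:leak}
\|P1_{S^+}-1_{S^+}\|\le3\sqrt\eta .
\end{equation}

For $g\in\cG$ let $g_R(x)=g(x/R)1_{S^+}(x/R)$. The spectral theorem gives $D_R(Pg_R)\le|S^+|/s^2$. By Lemma \ref{L:hom}(a), along a subsequence each $Pg_R$ converges in $L^2(Q_2)$ to some $u_g$ with $a^+\int_{S^+}|\nabla u_g|^2\le|S^+|/s^2$. If $a^+$ is large, the Poincar\'e inequality gives $\|u_g-\bar u_g\|_{L^2(S^+)}\le\sqrt\eta$. By \eqref{e:leak} and the symmetry of $P$, $|\bar u_g-\bar g|\le3\sqrt{\eta/|S^+|}$. Hence $\|u_g-\bar g\|_{L^2(S^+)}\le4\sqrt\eta$.

By Chebyshev's inequality, on three quarters of $Q_r$ we have $|u_g-\bar g|<\eta_1/4$ for all $g\in\cG$. So for large $R$ in the subsequence, at least half of the sites $x\in RQ_r$ satisfy
\[
|Pg_R(y)-\bar g|<\eta_1/2\qquad\text{for all }g\in\cG,\ y\in B(x,m).
\]
Taking $g=1$ shows that the walk from $y$ ends outside $RS^+$ with probability less than $\eta_1/2$. Thus $|E^y_\kappa g(X_{s^2R^2}/R)-\bar g|<\eta_1$ for all $g\in\cG$. Since $|y|/(sR)<\delta/3$ for large $R$, the lemma holds with $\rho=|Q_r|/2$.
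\end{proof}

The second pattern is a screen of small conducting cubes, each joined by its own thin fibre to a small ball around $y^*=-\frac12e_1$.

\begin{lemma}\label{L:fibre}
Let $d\ge3$ and $0<\delta<1/4$. There is a pattern $S(\delta)$ with $b^\pm(S(\delta))\le\delta$ for which the following holds. Let $\tau$ be the hitting time of $\{x:|x/R-y^*|\le\delta\}$. If $a\ge1/A$ and $a^+$ is large enough, then the property
\[
y_1\ge0\quad\text{and}\quad P^y_\kappa(\tau\le4R^2)\ge1/3
\]
is $\rho$-common, where $\rho>0$ depends only on $d$ and $A$.
\end{lemma}

\begin{proof}
Let $r$ be a small power of two. Let $Z'_j$ be those cubes $4rj+[0,r)^{d-1}$, $j\in\Z^{d-1}$, which lie in $[-\frac12,\frac12)^{d-1}$. Their union $Z'$ has $(d-1)$-dimensional volume $4^{1-d}$. Put $Z_j=[-r,0)\times Z'_j$, with centre $z_j$. Take smooth cutoffs $\zeta_j$, supported in $2Z_j$ and equal to $1$ near $\overline{Z_j}$, with $|\nabla\zeta_j|\le C/r$. Then
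\[
f_1(y)=y+\sum_j\zeta_j(y)(z_j-y)
\]
equals $z_j$ near $\overline{Z_j}$. Moreover $\int|\nabla f_1-I|^2\le Cr\le\delta/4$ if $r$ is small.

Let $\ell_j$ be the segment which starts at the centre of the face $\{y_1=-r\}$ of $Z_j$, runs towards $y^*$, and stops at distance $\delta/2$ from it. The compact sets $\overline{Z_j}\cup\ell_j$ are disjoint. Since $d\ge3$, a segment has zero capacity. So there are smooth $\chi_j$, equal to $1$ near $\ell_j$ and supported in arbitrarily small neighbourhoods of $\ell_j$, with $\|\chi_j\|_{H^1}$ arbitrarily small. We can therefore arrange that
\[
f=f_1+\sum_j\chi_j(z_j-f_1)
\]
equals $z_j$ near $\overline{Z_j}\cup\ell_j$ and satisfies $\int|\nabla f-I|^2\le\delta$.

Let $S_j^+$ be the union of $Z_j$ and all cubes of a very fine dyadic grid whose closures meet $\ell_j$. It is a connected polycube in $\{-3/4<y_1<0\}$, and $f=z_j$ near its closure. Put $S^+=\bigcup_jS_j^+$. Let $S^-$ be a dyadic cube of volume at most $\delta$ in $Q_1\cap\{y_1<-3/4\}$. Then $b^\pm\le\delta$.

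The function $u_R(x)=E^x_\kappa e^{-\tau/R^2}$ minimises $R^{2-d}\sum_{e\in E_d}\kappa_e|\nabla u(e)|^2+\|u\|_{L^2(\R^d)}^2$ among functions equal to $1$ on the target. Compare it with $g(\Psi/R)$, where $g$ is a fixed cutoff supported inside $Q_2$ and equal to $1$ near the closure of $Q_1$. By Lemma \ref{L:hom}(b), $D_R(u_R)\le C(1+a)$ for large $R$. So a subsequence converges in $L^2(Q_2)$ to some $u\in H^1(Q_2)$ with $D(u)\le C(1+a)$, and $u=1$ on $\{|y-y^*|<\delta\}$.

This ball meets each $S_j^+$ in a set of positive volume. The Poincar\'e inequality on $S_j^+$ and the trace inequality on $Z_j$ give
\[
\int_{Z'}|u(0,y')-1|^2dy'\le C(S)(1+a)/a^+ .
\]
Since $\alpha=a$ on $\{y_1>0\}$, for $0<t<1$ we also have
\[
\int_{Z'}|u(t,y')-u(0,y')|^2dy'\le t\,D(u)/a\le Ct(1+A).
\]
So there is $t_1=t_1(d,A)>0$ such that, if $a^+$ is large, $u(t,\cdot)>3/4$ on at least half of $Z'$ for every $0<t<t_1$. Put $\rho=4^{-d}t_1$. Then $\{y_1>0,\ u>3/4\}$ has volume at least $2\rho$. For large $R$ in the subsequence, at least $\rho R^d$ sites $x$ therefore satisfy $y_1\ge0$ and $u_R(y)>1/2$ for all $y\in B(x,m)$. Finally, $P^y_\kappa(\tau\le4R^2)\ge u_R(y)-e^{-4}$.
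\end{proof}

\begin{proof}[Proof of Theorem \ref{T:ex}]
By Theorems \ref{T:lim} and \ref{T:weak}, only the quenched assertions remain. In case (a), fix $j$ and let $\mathcal N$ be the set of steps which use $S(\pi_j,\delta_j)$ as the first step of a block. In case (b), let $\mathcal N$ contain all steps. In either case $\sum_{n\in\mathcal N}\theta_n=\infty$, and the constant $\rho$ of the relevant lemma is the same for all $n\in\mathcal N$.

Write $\Pi_n$ for the set $\Pi$ of step $n$. Let $A_n$ be the event that, for some $z\in\Pi_n$ with $\gamma_z$ the identity and $-z\in R_nQ_2$, every site of $B(-z,n)$ has the property in the lemma for the configuration $\mu^n$ recentred at $z$. At most one $z$ can qualify. Sum over $z$, use stationarity, and apply the lemma with $m=n$. For $R_n$ large enough we obtain
\begin{equation}\label{e:An}
\bP(A_n)\ge\theta_nR_n^{-d}\cdot\frac1{2^dd!}\cdot\frac{\rho R_n^d}2=c\rho\theta_n .
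\end{equation}

Let $A'_n=A_n\cap B_n$. By independence, $\bP(A_n')\ge c\rho\theta_n/2$ for large $n\in\mathcal N$. On the other hand, $A_n'\subset\{0\in\Pi_n+R_nQ_2\}$. These larger events are independent and have probability $4^d\theta_n$. So $\bP(A'_k\cap A'_n)\le C(\rho)\bP(A'_k)\bP(A'_n)$ for large $k\ne n$ in $\mathcal N$. By the Kochen--Stone lemma \cite{KS}, with positive probability infinitely many $A'_n$ occur. On $A'_n$, Theorem \ref{T:lim} transfers the property from $\mu^n$ to $\mu$ with an error of at most $1/n$, because $4R_n^2\le\eps_n^{-2}$.

(a) With positive probability, then, for every site $y$ there are arbitrarily large $t$ such that the $P^y_\om$-law of $(X_t-y)/\sqrt t$ is within $2\delta_j$ of $\pi_j$. This event is translation invariant, so it has probability one. Intersecting over $j$ shows that a.s.\ every law on $\R^d$ is a limit point.

(b) Suppose that infinitely many $A_n'$ occur, and fix a site $y$. Along these $n$, put $\eps=1/(2R_n)$. With $P^y_\om$-probability at least $1/3-1/n$, the path $\eps(X_{t/\eps^2}-y)$, $t\le1$, comes within $1/n$ of a point $w_n$. This point is determined by the environment and satisfies $1/4\le|w_n|\le C$. Pass to a subsequence with $w_n\to w\ne0$. If the laws of these paths converged to that of $\sigma W$, then $\sigma W$ would hit every closed ball around $w$ by time $1$ with probability at least $1/3$. This is impossible, since points are polar.

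So, with positive probability, convergence to $\sigma W$ fails from every starting site. By ergodicity this holds almost surely. Since $m_-<\infty$, Theorem \ref{T:pos}(b) shows that the quenched finite dimensional distributions do converge to those of $\sigma W$. Hence the quenched laws are almost surely not tight.
\end{proof}

\end{document}
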